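\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{openquestion}[theorem]{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\Cost}{\mathsf C}
\newcommand{\m}{\mathsf m}
\newcommand{\di}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
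\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Exc}{Exc}

\begin{document}

\title{Logarithmic regularity of order greater than one half\\ for the continuity equation with $BV$ vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that divergence-free vector fields of bounded variation on the $d$-dimensional torus propagate logarithmic regularity of order $3d^2/(6d^2-1)>1/2$. In particular, mixing a set to scale $\varepsilon$ by an incompressible flow on $\T^2$ costs at least $c\,|\log\varepsilon|^{12/23}$ in the $L^1$ norm of the velocity gradient. The previous general bound on the mixing scale in Bressan's problem was a tower of exponentials.
\end{abstract}

\tableofcontents

\section{Introduction and main result}

Let $d\ge2$ and $\T^d=\R^d/\mathbb Z^d$. We consider bounded solutions of
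\begin{equation}\label{CE}\tag{CE}
\partial_tu+\dive(bu)=0,\qquad u_0=\bar u,\qquad\text{in }[0,T]\times\T^d,
\end{equation}
where $b\in L^1([0,T];BV(\T^d;\R^d))$ is divergence-free. The \emph{cost} of $b$ up to time $t$ is
\[
\Cost_t(b):=\int_0^t|Db_s|(\T^d)\di s .
\]
By Ambrosio's extension \cite{Amb} of the DiPerna--Lions theory \cite{DL}, \eqref{CE} has a unique bounded weak-star continuous solution, and this solution is transported by a measure preserving flow. We ask how much regularity of $\bar u$ survives at a given cost. A closely related question is how finely a set can be mixed. Following Bressan \cite{Bre}, a set is \emph{mixed at scale $\varepsilon$ with accuracy $\kappa\in(0,1/2)$} if its density in every ball of radius $\varepsilon$ lies in $[\kappa,1-\kappa]$.

For $W^{1,p}$ fields with $p>1$ both questions have sharp answers. Crippa and De Lellis \cite{CDL} proved that the mixing scale decays at most exponentially in $\int_0^t\norm{\nabla b_s}_{L^p}\di s$ (see also \cite{IKX,Leg,Sei}), and this rate is attained \cite{ACM}. Bru\'e and Nguyen \cite{BN} proved that the log-Sobolev functional of order $p$,
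\begin{equation}\label{logsob}
\int_{B_{1/3}}\int\frac{|u_t(x+h)-u_t(x)|^2}{|h|^d\log(1/|h|)^{1-p}}\di x\di h,
\end{equation}
remains finite, and that no higher order does. Other approaches are in \cite{MS,BCDJ}.

These arguments use maximal functions or singular integrals, and they fail for $p=1$. Bressan conjectured that the exponential bound nevertheless holds in that case, and \cite{BN} ends by asking for an endpoint regularity estimate that would imply it. The conjecture is true for gradients in a Hardy space \cite{HSSS} and for shear flows \cite{Coo}. However, Bou-Rabee and Cooperman \cite{BC} have recently disproved it in general, by mixing to scale $\varepsilon$ at cost $O(|\log\varepsilon|/\log|\log\varepsilon|)$. In the opposite direction, the only explicit estimate in the literature for general $BV$ fields appears to be that of Huysmans and Said \cite{HS}. It bounds the inverse of the mixing scale by a tower of exponentials whose height grows exponentially with the cost.

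We replace the tower by a single exponential of a power of the cost, and the power is smaller than $2$.

\begin{theorem}\label{thm:intro}
Let $d\ge2$, let $b\in L^1([0,T];BV(\T^d;\R^d))$ be divergence-free, and set
\[
\alpha:=\frac{3d^2}{6d^2-1}>\frac12 .
\]
For every $\bar u\in L^\infty(\T^d)$, $t\in[0,T]$ and $0<|h|<1/3$, the solution of \eqref{CE} satisfies
\begin{equation}\label{main}
\norm{u_t(\cdot+h)-u_t}_{L^1}\lesssim_d\sup_{|a|\le|h|^{1/4}}\norm{\bar u(\cdot+a)-\bar u}_{L^1}
+\norm{\bar u}_{L^\infty}\frac{1+\Cost_t(b)}{\log(1/|h|)^{\alpha}} .
\end{equation}
Moreover, if at time $t$ the flow has mixed a set $\Omega$ of finite perimeter at scale $\varepsilon$ with accuracy $\kappa$, then
\begin{equation}\label{mix}
\varepsilon\ge\exp\Big(-C\big(1+\Cost_t(b)\big)^{2-\frac1{3d^2}}\Big),
\end{equation}
where $C$ depends only on $d$, $\kappa$ and the perimeter of $\Omega$.
\end{theorem}

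For $d=2$ the exponents are $12/23$ and $23/12$. By \cite{BC}, \eqref{main} is false with $\alpha=1$. We do not claim that our exponent is optimal.

We now describe the proof and the role of the value $1/2$. Suppose that a cost $K$ is available to cross $N=\log(1/|h|)$ scales. The $L^1$ norm of the mollified gradient is monotone in the scale, so at a typical scale it changes only by $K/N$. This pigeonhole argument is taken from \cite{HS}. Where the gradient concentrates, the field is then a shear up to an error $K/N$. In a box of aspect ratio $\Lambda$ aligned with the shear, the deformation has size $K/\Lambda+\Lambda K/N$. Thus anisotropic regularization, in the spirit of Bouchut \cite{Bou} and Ambrosio \cite{Amb}, can only be effective when $K\ll N^{1/2}$. Three further ideas take us past this threshold.

First, we use the max-flow min-cut theorem to select a long range of scales in which almost all the cost spent near the transported set is \emph{absorbed} by that set, each particle absorbing at most $K$. A region not yet reached by the set is then almost rigid.

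Second, we show that such a region can only be invaded through a single moving front. The layers at different distances from the front are disjoint, so one of them carries very little cost. At that scale the field consists of two rigid blocks sliding on each other. No fresh particles reach the sliding surface, and this improves the bound on the cost spent at the front.

Third, once that cost is small enough, a nonlinear estimate in thin ellipsoids reduces it further, until the front cannot move.

The last two steps need a direction of shear that does not depend on time. It is provided by Lemma~\ref{lem:dir}, a quantitative relative of Alberti's rank-one theorem \cite{Alb} and of the tangent fields of Alberti, Cs\"ornyei and Preiss \cite{ACP}. Its proof uses a solution of a Monge--Amp\`ere equation as a test function, an idea that appears in Serre's work on compensated integrability \cite{Ser}.

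In Section~\ref{sec:reg} we reduce \eqref{main} to a local statement, Proposition~\ref{prop:key}. Section~\ref{sec:exc} contains three lemmas on vector fields, and Section~\ref{sec:key} proves the local statement. The mixing estimates are deduced in Section~\ref{sec:mix}.

\paragraph{Notation.}
$B(z,r)$ is a ball, $B_r=B(0,r)$, $|\Omega|$ is Lebesgue measure, and $\m_r=\mathbf 1_{B_r}/|B_r|$. We write $(\nabla v)_{ij}=\partial_jv_i$. For a unit vector $e$ we set $P_e=I-e\otimes e$. For a matrix $Y$, $|Y|$ is the Euclidean norm, and
\[
|Y|_*=\tr(Y^TY)^{1/2}=\max\{\Xi:Y\mid\Xi\text{ orthogonal}\}
\]
is the nuclear norm. The \emph{excesses} of a vector field in a ball are
\[
\Exc(v,B)=\int_B|\nabla v|-\Big|\int_B\nabla v\Big|,\qquad
\Exc_*(v,B)=\int_B|\nabla v|_*-\Big|\int_B\nabla v\Big|_* .
\]
Note that $\Exc_*(v,B)=\min_\Xi\int_B(|\nabla v|_*-\Xi:\nabla v)$ increases with $B$. We put $\gamma=d/(d-1)$. Implicit constants depend only on $d$, unless stated otherwise.

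\section{Regularity result}\label{sec:reg}

This section concerns \eqref{main}. We begin by recording what it says about the functionals of \cite{BN}.

\begin{remark}
Let $\bar u\in BV(\T^d)$ with $|\bar u|\le1$. Then \eqref{main} gives
\[
\sup_{0<|h|<1/3}\log(1/|h|)^\alpha\int_{\T^d}|u_t(x+h)-u_t(x)|^2\di x\lesssim1+\Cost_t(b)+\norm{\bar u}_{BV}.
\]
Integrating in $h$, the same quantity bounds \eqref{logsob} for every $0<p<\alpha$, up to a constant depending on $p$ and $d$. This includes $p=1/2$.
\end{remark}

\subsection{The key proposition}

All our parameters are powers of one large number $\omega$:
\begin{equation}\label{par}
\begin{gathered}
A=\omega^{100},\qquad K=A^{3d^2},\qquad M_*=(\omega^2A)^d,\qquad\varphi=\omega^{-7}A^{-1/2}M_*^{-3/2},\qquad L=\omega/\varphi,\\
\theta=(\omega^6M_*)^{-1/4},\qquad\Pi=\omega A/K,\qquad W=AL/K,\qquad W_1=(\theta^4/K)^{1/\gamma}.
\end{gathered}
\end{equation}
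Since $W/W_1\le\omega^{5d+12}A^{-(d-1)/2}$ and $W_1\le K^{-1/2}$, we have
\begin{equation}\label{par2}
\Pi\le W\le W_1/\omega,\qquad W_1\le\theta^4 .
\end{equation}
The notation $o(\cdot)$ always refers to $\omega\to\infty$.

In the next statement $f$ plays the role of the transported set. The second inequality in (H3) says that $f$ absorbs the cost, with capacity $K$, up to a small remainder $w$.

\begin{proposition}\label{prop:key}
Let $\omega\ge\omega_0(d)$. Let $b$ be a smooth bounded divergence-free field on $[0,T]\times\R^d$. Let $0\le f\le1$ and $w\ge0$ be bounded Borel functions, and write $\cL=\partial_t+b\cdot\nabla$. Assume:
\begin{itemize}
\item[(H1)] $f_0=0$ in $B_{10}$, $\int_{B_1}b_t=0$ for all $t$, and $\int_0^T\!\int_{B_{10}}|\nabla b|\le K$.
\item[(H2)] $\int_0^T\big(\Exc(b_t,B_{10})+\Exc_*(b_t,B_{10})+\int_{B_{10}}w_t\big)\di t\le W$.
\item[(H3)] For every $I=[t_0,t_1]\subset[0,T]$ and every Lipschitz $\zeta\ge0$ on $I\times\R^d$ vanishing outside $I\times B_{10}$,
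\begin{align*}
\Big|\int f_{t_1}\zeta_{t_1}-\int f_{t_0}\zeta_{t_0}-\int_I\!\int f\,\cL\zeta\Big|&\le e^{-10dL}\norm{\nabla\zeta}_\infty,\\
\int_I\!\int|\nabla b|\,\zeta&\le K\Big(\int f_{t_0}\zeta_{t_0}+\int_I\!\int f(\cL\zeta)_+\Big)+\int_I\!\int w\zeta+e^{-10dL}\norm{\nabla\zeta}_\infty .
\end{align*}
\end{itemize}
Then $\int_{B_1}f_T\le1/K$.
\end{proposition}

\subsection{Proof of the regularity estimate}

We prove \eqref{main} at time $t=T$, assuming Proposition~\ref{prop:key}.

\step{Step 1: reductions.}
Mollifying $b$ does not increase its cost. By uniqueness \cite{Amb}, the corresponding solutions converge weakly-star at time $T$, and the left side of \eqref{main} is lower semicontinuous. So we may assume that $b$ is smooth. Let $\Phi_t$ be its flow and $\Cost=\Cost_T(b)$.

We may also assume that $N=\log(1/|h|)$ is large. Choose $\omega$ so that $N=K^2/A$, that is, $K=N^\alpha$. Put $R_*=20e^{-N/4}$. By the layer cake formula it suffices to prove, for $\bar u=\mathbf 1_\Omega$, that
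\begin{equation}\label{goal}
\norm{u_T(\cdot+h)-u_T}_{L^1}\lesssim\varepsilon_1:=\fint_{B_{2R_*}}\norm{\bar u(\cdot+a)-\bar u}_{L^1}\di a+\frac{1+\Cost}K .
\end{equation}
Let $\Omega'=\{x\in\Omega:\bar u*\m_{R_*}(x)\ge1/2\}$. On each of the two sets below, $|\bar u-\bar u*\m_{2R_*}|\ge2^{-d-1}$. Hence
\begin{equation}\label{init}
|\Omega\setminus\Omega'|+|\{z\notin\Omega:\dist(z,\Omega')<R_*\}|\lesssim\varepsilon_1 .
\end{equation}

\step{Step 2: choice of the scales.}
Let $\bar n=\lfloor N/(80dL)\rfloor$ and $R_k=e^{-N/4-20dLk}$ for $0\le k\le\bar n$. Then $R_k\ge e^{-N/2}$ and $\bar nW\gtrsim K$. Define $b^{\bar n}=b$ and $b^k=b^{k+1}*\m_{10R_k}$. The numbers
\[
\mathcal E_k=\int_0^T\!\!\int_{\T^d}\frac{(\Exc+\Exc_*)(b^{k+1}_t,B(z,10R_k))}{|B_{10R_k}|}\di z\di t
\]
are the increments of $k\mapsto\iint(|\nabla b^k|+|\nabla b^k|_*)$. Therefore $\sum_k\mathcal E_k\lesssim\Cost$.

Let $\mu=|\nabla b|\di z\di t$. Partition $\Omega'$, up to a null set, into finitely many \emph{pieces} $\Omega_i$ of positive measure. Partition $[0,T]\times\T^d$ into finitely many \emph{cells} $\Sigma_l$. Take both so small that $\dist(\Phi_t(y),z)$ oscillates by at most $R_{\bar n}$ for $y\in\Omega_i$ and $(t,z)\in\Sigma_l$. Call $\Omega_i$ and $\Sigma_l$ \emph{$k$-adjacent} if this distance is somewhere less than $100R_k$. For a union of pieces $F$, let $\mathcal N_k(F)$ be the union of the cells that are $k$-adjacent to a piece of $F$. Set
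\[
\Psi_k=\max_F\big\{K|F|-\mu(\mathcal N_k(F))\big\}.
\]
This is nondecreasing in $k$ and lies in $[K|\Omega'|-\Cost,K|\Omega'|]$. Thus we can fix $k<\bar n$ with
\[
\mathcal E_k+\Psi_{k+1}-\Psi_k\lesssim\Cost/\bar n\lesssim W\Cost/K .
\]
Write $R=R_k$ and $\tilde b=b^{k+1}=b*\varrho$, where $\varrho$ is an even probability kernel supported in $B_{20R_{k+1}}$. Let $F$ attain $\Psi_k$. Then $|\Omega'\setminus F|\le\Cost/K$.

\step{Step 3: absorption.}
Let $\Sigma\subset\mathcal N_k(F)$ be a union of cells, and let $F_\Sigma$ be the union of the pieces of $F$ that are $(k+1)$-adjacent to it. Since $\mathcal N_{k+1}(F\setminus F_\Sigma)\subset\mathcal N_k(F)\setminus\Sigma$, testing $\Psi_{k+1}$ with $F\setminus F_\Sigma$ gives
\[
\mu(\Sigma)\le K|F_\Sigma|+\Psi_{k+1}-\Psi_k .
\]
By the max-flow min-cut theorem there are numbers $\pi_{il}\ge0$, indexed by the $(k+1)$-adjacent pairs with $\Omega_i\subset F$, such that
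\[
\sum_l\pi_{il}\le K|\Omega_i|,\qquad\sum_i\pi_{il}\le\mu(\Sigma_l),\qquad\sum_{i,l}\pi_{il}\ge\mu(\mathcal N_k(F))-(\Psi_{k+1}-\Psi_k).
\]
Omitting cells of zero mass, write
\[
\mu|_{\mathcal N_k(F)}=\mu^a+\mu^w,\qquad\mu^a=\sum_{i,l}\frac{\pi_{il}}{\mu(\Sigma_l)}\,\mu|_{\Sigma_l}.
\]
Then $\mu^w\ge0$ has mass $\lesssim W\Cost/K$.

Let $\zeta\ge0$ be Lipschitz on $I\times\T^d$, where $I=[t_0,t_1]$. If $\pi_{il}>0$, $y\in\Omega_i$ and $(t,z)\in\Sigma_l$ with $t\in I$, then
\[
(\zeta*\varrho)(t,z)\le\sup_{s\in I}\zeta(s,\Phi_s(y))+CR_{k+1}\norm{\nabla\zeta}_\infty .
\]
The supremum is at most $\zeta(t_0,\Phi_{t_0}(y))+\int_I(\partial_t\zeta+b\cdot\nabla\zeta)_+(s,\Phi_s(y))\di s$. Average over $y\in\Omega_i$ and sum over $i,l$. With $f_t=\mathbf 1_{\Phi_t(F)}$ we obtain
\begin{equation}\label{absorb}
\int_{I\times\T^d}\zeta*\varrho\di\mu^a\le K\Big(\int f_{t_0}\zeta_{t_0}+\int_I\!\int f(\partial_t\zeta+b\cdot\nabla\zeta)_+\Big)+CR_{k+1}\norm{\nabla\zeta}_\infty\,\mu(\{\zeta*\varrho>0\}).
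\end{equation}

\step{Step 4: moving frames.}
Consider the trajectories $z(t)$ of the divergence-free field $\tilde b*\m_R$, and the tubes $\mathcal Z=\{(t,z):\dist(z,z(t))<20R\}$. Call a trajectory \emph{good} if $\dist(z(0),\Omega')\ge R_*$ and
\[
\mu(\mathcal Z)\le KR^d,\qquad\mu^w(\mathcal Z)+\int_0^T(\Exc+\Exc_*)(\tilde b_t,B(z(t),10R))\di t\le WR^d .
\]
By \eqref{init}, Fubini's theorem and Chebyshev's inequality, the set $\mathcal G$ of endpoints $z(T)$ of good trajectories has measure at least $1-|\Omega|-C\varepsilon_1$. We claim that
\begin{equation}\label{onG}
f_T*\m_R\lesssim1/K\qquad\text{on }\mathcal G .
\end{equation}

Fix a good trajectory, and let $\bar t$ be the last time at which $\dist(z(t),\Phi_t(F))\ge20R$. If $\bar t=T$ there is nothing to prove. Otherwise the part of $\mathcal Z$ after $\bar t$ lies in $\mathcal N_k(F)$, so $\mu=\mu^a+\mu^w$ there. On $[\bar t,T]$ we apply Proposition~\ref{prop:key} to
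\[
\frac{\tilde b_t(z(t)+R\,\cdot)-\dot z(t)}R,\qquad f_t(z(t)+R\,\cdot),\qquad(\mu^w*\varrho)_t(z(t)+R\,\cdot).
\]
Conditions (H1) and (H2) hold by construction. Condition (H3) follows from the equation for $f$, from $|\nabla\tilde b|\le|\nabla b|*\varrho$, and from \eqref{absorb}. Indeed $\int\!\int_{B(z(t),10R)}|b-\tilde b|\lesssim R_{k+1}KR^d$, so after rescaling all errors are $\lesssim K^2e^{-20dL}\norm{\nabla\zeta}_\infty$. This proves \eqref{onG}.

\step{Step 5: conclusion.}
Let $v=u_T*\m_R$. By \eqref{onG}, $\int_{\mathcal G}v\lesssim1/K+|\Omega\setminus F|\lesssim\varepsilon_1$. Since $u_T$ is an indicator function and $\int v=|\Omega|$,
\[
\frac12\fint_{B_R}\fint_{B_R}\norm{u_T(\cdot+a-a')-u_T}_{L^1}\di a\di a'=\int v(1-v)\le2\int_{\mathcal G}v+1-|\mathcal G|-|\Omega|\lesssim\varepsilon_1 .
\]
Hence $\fint_{B_R}\norm{u_T(\cdot+a)-u_T}_{L^1}\di a\lesssim\varepsilon_1$. As $|h|\le R/2$, writing $h=a+(h-a)$ and averaging over $a\in B_{R/2}$ gives \eqref{goal}. \qed

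\section{Vector fields with small excess}\label{sec:exc}

\subsection{Monotonicity and barriers}

A field with small excess is almost monotone in a half-space of directions. This yields a Harnack inequality for its gradient.

\begin{lemma}\label{lem:mono}
Let $v$ be smooth on a closed ball $B$. There are unit vectors $a,n$ and a function $0\le\iota\le2|\nabla v|$ with $\int_B\iota=\Exc(v,B)$ such that, for all $\kappa\in(0,1]$ and all unit vectors $\vartheta$,
\begin{equation}\label{mono}
|\nabla v|\le\frac{2\sqrt d}\kappa\,a\cdot\partial_\vartheta v+\frac{2d}{\kappa^2}\,\iota\qquad\text{if }n\cdot\vartheta\ge\kappa .
\end{equation}
Moreover, let $\triangle$ be a triangle with vertices $p_-,z,p_+$ and diameter at most $s/\kappa$. Assume that $\triangle+B_{\kappa s}\subset B$ and $\pm n\cdot(p_\pm-z)\ge\kappa s$. Then
\begin{equation}\label{harnack}
\int_{B(z,\kappa s/2)}|\nabla v|\lesssim_{d,\kappa}\int_{[p_-,p_+]+B_{\kappa s}}|\nabla v|+\int_{\triangle+B_{\kappa s}}\iota .
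\end{equation}
\end{lemma}

\begin{proof}
Choose $Z$ with $|Z|=1$ and $Z:\int_B\nabla v=|\int_B\nabla v|$. Put $\iota=|\nabla v|-Z:\nabla v$, so that $\big|\nabla v-|\nabla v|Z\big|^2=2|\nabla v|\iota$. Take a unit vector $a$ with $|Z^Ta|\ge d^{-1/2}$, and set $n=Z^Ta/|Z^Ta|$. Then $a\cdot\partial_\vartheta v\ge\kappa d^{-1/2}|\nabla v|-(2|\nabla v|\iota)^{1/2}$, which gives \eqref{mono}.

For $y\in B_{\kappa s}$, the increment of $a\cdot v$ from $p_-+y$ to $p_++y$ is the same along the segment and along the two sides through $z+y$. On those two sides \eqref{mono} applies with $\kappa^2$ in place of $\kappa$. Integrating in $y$ gives \eqref{harnack}.
\end{proof}

An almost monotone field is bounded, up to a small potential. The amount of material that it can carry into a ball is therefore superlinear in the error.

\begin{lemma}\label{lem:barrier}
For $C_0\ge1$ there is $c=c(d,C_0)>0$ with the following property. Let $v$ be smooth on $I\times\overline{B_1}$, and let $g\ge0$ be bounded. Assume
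\[
|\nabla v|\le C_0\,a(t)\cdot\partial_{n(t)}v+g,\qquad|a|\le1=|n|,\qquad\int_I\!\int_{B_1}(|v|+g)\le c .
\]
Then there is a Lipschitz function $\zeta$ with $\mathbf 1_{B_{1/4}}\le\zeta_t\le\mathbf 1_{B_{1/2}}$, $|\nabla\zeta|\le8$ and
\[
\int_I\!\int(\partial_t\zeta+v\cdot\nabla\zeta)_+\lesssim_{d,C_0}\Big(\int_I\!\int_{B_1}g\Big)^\gamma .
\]
\end{lemma}

\begin{proof}
Fix $t$. The functions $\psi=2C_0\,a\cdot v\pm v_i$ satisfy $\partial_\vartheta\psi\ge-2g$ for unit vectors with $|\vartheta-n|\le1/(2C_0)$. For $z\in B_{1/2}$, compare $\psi(z)$ with $\psi(z\pm s\vartheta)$, and average over these $\vartheta$ and over $s\in(1/4,1/2)$. This bounds $\psi(z)$ from both sides, and so
\[
|v(z)|\le C\norm{v}_{L^1(B_1)}+C\int_{B_1}\frac{g(y)}{|z-y|^{d-1}}\di y .
\]
Let $\bar g=\iint g$ and $\rho=(\bar g/c)^{1/(d-1)}$; if $\bar g=0$, drop the terms containing $g$. Split the last integral at $|z-y|=\rho$, and set
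\[
Y'(t)=C\norm{v_t}_{L^1}+C\rho^{1-d}\norm{g_t}_{L^1},\qquad Y(\min I)=0 .
\]
Then $\int_I\int_{B_{1/2}}(|v|-Y')_+\lesssim\rho\bar g\lesssim\bar g^\gamma$. Also $Y\le2Cc\le1/8$ for small $c$. Take $\zeta=\min\{1,8(\frac12-|z|-Y(t))_+\}$.
\end{proof}

\subsection{Directions attached to a small set}

In the next lemma the directions depend only on the balls, and not on the field.

\begin{lemma}\label{lem:dir}
Let $B^1,\dots,B^k\subset B_{1/2}$ be balls of the same radius $\rho$, with $m:=k\rho^d\le1$. There are unit vectors $e^1,\dots,e^k$ with the following property. For every smooth divergence-free $v$ on $\overline{B_2}$ there is a function $0\le g\lesssim|\nabla v|$ with
\begin{equation}\label{dir0}
\int_{B_2}g\lesssim\Exc_*(v,B_2)+m^{1/(2d)}\int_{B_2}|\nabla v|,
\end{equation}
such that on each $B^i$, with $e=e^i$ and a constant vector $a\perp e$, $|a|\le1$,
\begin{equation}\label{dir}
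|\nabla v\,P_e|+|\nabla(e\cdot v)|\le(|\nabla v|\,g)^{1/2},\qquad|P_e\nabla(e\cdot v)|\le g,\qquad|\nabla v|\le2a\cdot\partial_ev+g .
\end{equation}
\end{lemma}

We use the following case of a theorem of Caffarelli, Nirenberg and Spruck \cite[Theorem 7.1]{CNS}. Let $B$ be a ball, and let $q$ be smooth and positive on $\overline B\times\R^d$. If the problem $\det\nabla^2\psi=q(x,\nabla\psi)$ in $B$, $\psi=0$ on $\partial B$, has a smooth convex subsolution vanishing on $\partial B$, then it has a strictly convex solution in $C^\infty(\overline B)$.

\begin{proof}
\step{Step 1: a small monotone map.}
Take $q_0\in C_c^\infty(\R^d;[0,1])$ equal to $1$ on $\bigcup B^i$, with $\int q_0\lesssim m$. Solve
\[
\det\nabla^2\psi=m+q_0(x+\nabla\psi)\quad\text{in }B_3,\qquad\psi=0\quad\text{on }\partial B_3,
\]
using the subsolution $|x|^2-9$. The map $x\mapsto x+\nabla\psi(x)$ is injective and has Jacobian at least $1$. Hence $\int\det\nabla^2\psi\lesssim m$, and Aleksandrov's maximum principle gives $\norm\psi_\infty\lesssim m^{1/d}$.

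For $z\in B_3$, the function $\psi(x)+|x-z|^2/2$ has an interior minimum point $x$, at which $z=x+\nabla\psi(x)$. Define $\mathbf T(z)=\nabla\psi(x)$. Convexity gives $|\mathbf T(z)|^2\le\psi(z)-\psi(x)\lesssim m^{1/d}$. The matrix $\nabla\mathbf T=\nabla^2\psi(I+\nabla^2\psi)^{-1}$ is symmetric and lies between $0$ and $I$. On $\bigcup B^i$ it has an eigenvalue at least $1/2$, because $\det\nabla^2\psi(x)\ge1$ there.

Let $e^i$ be a top eigenvector of $\fint_{B^i}\nabla\mathbf T$. Put $\tilde{\mathbf T}=\mathbf T*\m_{2\rho}$ and $S=(\dive\tilde{\mathbf T})I-\nabla\tilde{\mathbf T}$ on $B_2$. On $B^i$ we have $\nabla\tilde{\mathbf T}\ge2^{-d}\fint_{B^i}\nabla\mathbf T\gtrsim e^i\otimes e^i$. The map $Y\mapsto(\tr Y)I-Y$ preserves the order of symmetric matrices, so
\[
0\le S\le dI\quad\text{on }B_2,\qquad S\gtrsim P_{e^i}\quad\text{on }B^i .
\]

\step{Step 2: the integral estimate.}
Choose an orthogonal matrix $\Xi$ with $\Xi:\int_{B_2}\nabla v=|\int_{B_2}\nabla v|_*$. Let $\tilde v=\Xi^Tv$, and write $\nabla\tilde v=OR$ with $O$ orthogonal and $R=(\nabla v^T\nabla v)^{1/2}$. The function $\iota_*=\tr R-\tr\nabla\tilde v$ has integral $\Exc_*(v,B_2)$, and $|(O-I)R^{1/2}|^2=2\iota_*$. For every symmetric $S'$ with $0\le S'\le dI$, the Cauchy--Schwarz inequality gives
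\begin{equation}\label{CS}
|\tr(S'\nabla\tilde v)-\tr(S'R)|\le|S'R^{1/2}|(2\iota_*)^{1/2}\le\tfrac12\tr(S'R)+d\iota_* .
\end{equation}
Moreover, summing over repeated indices,
\[
\tr(S\nabla\tilde v)=\partial_i(\tilde{\mathbf T}_i\,\partial_j\tilde v_j)-\partial_j(\tilde{\mathbf T}_i\,\partial_i\tilde v_j).
\]
Let $\chi\in C_c^\infty(B_2;[0,1])$ equal $1$ on $B_1$. Integration by parts gives $|\int\chi\tr(S\nabla\tilde v)|\lesssim m^{1/(2d)}\int_{B_2}|\nabla v|$. By \eqref{CS}, the function $g=C(\chi\tr(SR)+\iota_*)$ satisfies \eqref{dir0}. We will take $C=C(d)$ large.

\step{Step 3: the pointwise estimates.}
On $B^i$ let $e=e^i$, $p=\tr(P_eR)$ and $\lambda=e\cdot Re$. Then $p\lesssim\tr(SR)$. First,
\[
|\nabla v\,P_e|=|RP_e|\le|R^{1/2}|\,|R^{1/2}P_e|\lesssim(|\nabla v|p)^{1/2}.
\]
Since $\dive v=0$, the same bound holds for $e\cdot\partial_ev=-\tr(\nabla v\,P_e)$. This proves the first inequality in \eqref{dir}.

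Next, write $\nabla v=O'R$ with $O'$ orthogonal. Positivity of $R$ gives $|P_eRe|\le(\lambda p)^{1/2}$ and $|P_eRP_e|\le p$. Hence
\[
|P_e\nabla(e\cdot v)|\le|e\cdot O'e|(\lambda p)^{1/2}+p .
\]
If $\lambda\le p$ this is at most $2p$. If $\lambda>p$, the identity $\tr(O'R)=0$ gives $|e\cdot O'e|\lesssim(p/\lambda)^{1/2}$, and the bound is again $\lesssim p$. This proves the second inequality.

Finally, \eqref{CS} with $S'=P_e$ gives
\[
\Xi e\cdot\partial_ev=\tr\nabla\tilde v-\tr(P_e\nabla\tilde v)\ge|\nabla v|-\tfrac32p-(d+1)\iota_* .
\]
Replacing $\Xi e$ by $a=P_e\Xi e$ changes the left side by at most $|e\cdot\partial_ev|\lesssim(|\nabla v|p)^{1/2}$. Young's inequality gives the third inequality.
\end{proof}

When $v$ depends smoothly on time, the objects in Lemmas~\ref{lem:mono} and~\ref{lem:dir} can be chosen Borel in time.

\section{Proof of the key proposition}\label{sec:key}

We assume (H1)--(H3), with $\omega$ large. All test functions below have gradient $\lesssim e^L$, and all volumes by which we divide are $\gtrsim e^{-dL}$. The exponential error terms in (H3) therefore contribute less than any power of $1/K$, and we omit them.

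Let $a(t),n(t),\iota$ be given by Lemma~\ref{lem:mono} for $b_t$ on $B_{10}$. Let $T_*$ be the largest $t\le T$ with $\int_0^t\int_{B_1}|\nabla b|\le\theta^3$. From now on all times belong to $[0,T_*]$. We study the flow near the point $e_d\in\partial B_1$.

\subsection{Rigid cones}

Write $z=(z',z_d)$, and call $-z_d$ the \emph{depth} of $z$. Set $\Gamma_k=\{|z'|\le-kz_d\}$ and
\[
\cK=\{\tfrac14\le-z_d\le4,\ |z'|\le100\},\qquad\cK^+=\{\tfrac18\le-z_d\le8,\ |z'|\le101\}.
\]
Changing the signs of both $a$ and $n$, we may assume $n_d\ge0$. Call $t$ \emph{steep} if $|n'(t)|>10^{-4}$.

At a steep time, apply \eqref{harnack} with $s=1$, $z=e_d$ and
\[
p_\pm=(1-c^2)e_d\pm c\,n'/|n'|,\qquad c=10^{-4}/2,\qquad\kappa=c^2/8 .
\]
Here $[p_-,p_+]+B_\kappa\subset B_1$. Fix a small dyadic number $\delta=\delta(d)$, and put $\delta_1=2^{10}\delta$. We obtain
\begin{equation}\label{steep}
\iint w_1\lesssim\theta^3+W\lesssim\theta^3,\qquad\text{where }w_1:=|\nabla b|\,\mathbf 1_{\{t\text{ steep}\}}\mathbf 1_{B(e_d,300\delta_1)} .
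\end{equation}

Let $s_0\in[e^{-L},2e^{-L}]$ be dyadic, and let $\mathcal S$ be the set of dyadic numbers in $[s_0,\delta_1]$. Let $X_t$ be the measure preserving flow of $b^0=b*\m_{s_0}$, and let $B^*=B((1+\delta)e_d,\delta/4)$. Set
\[
w_2=(\iota+w)\mathbf 1_{B_{10}}/W_1+w_1/\theta^2 .
\]
By \eqref{par2} and \eqref{steep}, $\iint w_2=o(1)$. For $x\in B^*$, let $\tau(x)$ be the largest $\tau\le T_*$ such that
\begin{align}
\int_0^\tau\!\int_{B(X_t(x),1000s_0)}|\nabla b|&\le\theta s_0^d,\label{stopa}\\
\int_0^\tau\!\int_{B(X_t(x),200s)}w_2&\le s^d\qquad\text{for all }s\in\mathcal S.\label{stopb}
\end{align}
The function $\tau$ is upper semicontinuous. We call $x$ \emph{alive} at time $t$ if $t\le\tau(x)$. The next lemma says that below an alive point there is a whole cone which is almost rigid and almost free of $f$.

\begin{lemma}\label{lem:cone}
Let $x,x'\in B^*$, $s\in\mathcal S$ and $t\le\tau(x)$. Then $|X_t(x)-x|\le\delta/16$, and
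\begin{gather}
\int_0^{\tau(x)}\!\!\int_{X_t(x)+s\cK}|b-\dot X_t(x)|\lesssim\theta^{1/2}s^{d+1},\label{cone1}\\
\int_{X_t(x)+s\cK}f_t\lesssim\frac{\theta^4}Ks^d,\qquad\int_0^{\tau(x)}\!\!\int_{X_t(x)+s\cK}|\nabla b|\lesssim\theta^4s^d,\label{cone2}\\
\int_0^{\tau(x)\wedge\tau(x')}|\dot X_t(x)-\dot X_t(x')|\di t\lesssim\theta^{1/2}\max\{|x-x'|,s_0\}.\label{rigid}
\end{gather}
Moreover, outside a subset of $B^*$ of measure $o(1)$, either $\tau(x)=T_*$ or equality holds in \eqref{stopa} at $\tau=\tau(x)$.
\end{lemma}

\begin{proof}
Write $X_t=X_t(x)$. Let $\tau'\le\tau(x)$ be maximal such that
\begin{equation}\label{boot}
\int_0^{\tau'}|\dot X_t|\di t\le\frac\delta{16},\qquad\int_0^{\tau'}\!\!\int_{X_t+s\cK^+}|\nabla b|\le\theta^{1/2}s^d\quad\text{for all }s\in\mathcal S .
\end{equation}
Apply the Poincar\'e inequality on the ball in \eqref{stopa} and on the overlapping cylinders $X_t+s\cK^+$. Summing a geometric series, we get \eqref{cone1} on $[0,\tau']$, even with $\cK^+$ in place of $\cK$.

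We can therefore use Lemma~\ref{lem:barrier}, after rescaling, for $b-\dot X_t$ on each ball $B(X_t+sz,s/8)$ with $z\in\cK$. Its first hypothesis is \eqref{mono}, with $g=C\iota$, and the rescaled integral of $g$ is $\lesssim W_1$ by \eqref{stopb}. Insert the resulting $\zeta$ in (H3). Since $f_0=0$, $W_1^\gamma=\theta^4/K$ and $W_1\le\theta^4$, a finite covering gives \eqref{cone2} on $[0,\tau']$.

We now improve \eqref{boot}, starting with its second integral.
\begin{itemize}
\item If $s<8s_0$, the integral is at most $\theta s^d$ by \eqref{stopa}.
\item If $s>\delta_1/8$, then $X_t+s\cK^+\subset B_1$ because $\delta$ is small. So the integral is at most $\theta^3\lesssim\theta^3s^d$.
\item In the remaining range, steep times contribute at most $\theta^2s^d$ by \eqref{stopb}. At the other times, apply \eqref{harnack} with $z\in X_t+s\cK^+$, $p_+=X_t-se_d/16$, $p_-=X_t-16se_d$ and $\kappa=1/200$. The tube around $[p_-,p_+]$ is covered by the sets $X_t+s'\cK$ with $s'\in\{s/8,s,8s\}$. By \eqref{cone2} and \eqref{stopb}, these times contribute $\lesssim\theta^4s^d$.
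\end{itemize}
Also, \eqref{cone1} with $s=\delta_1$ and the condition $\int_{B_1}b_t=0$ give $\int_0^{\tau'}|\dot X_t|\lesssim\theta^{1/2}$. Thus all inequalities in \eqref{boot} are strict, and $\tau'=\tau(x)$.

For \eqref{rigid}, let $s$ be the smallest element of $\mathcal S$ with $s\ge|x-x'|$. As long as $|X_t(x)-X_t(x')|\le2s$, the sets $X_t(x)+s\cK$ and $X_t(x')+s\cK$ overlap in measure $\gtrsim s^d$. So \eqref{cone1} and a continuity argument give \eqref{rigid}.

Finally, if neither alternative in the last assertion holds for $x$, then \eqref{stopb} is an equality for some $s=s(x)$. By Vitali's lemma, choose disjoint balls $B(x_i,500s(x_i))$ whose fivefold dilations cover all such $x$. By \eqref{rigid}, the corresponding space-time tubes in \eqref{stopb} are disjoint. Hence $\sum_is(x_i)^d\le\iint w_2=o(1)$.
\end{proof}

By \eqref{rigid}, $X_t$ changes the relative position of two alive points by $o(1)\max\{|x-x'|,s_0\}$. We will often use this without comment.

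\subsection{Reduction to a decay estimate}

\begin{proposition}\label{prop:alive}
There is $x\in B^*$ with $\tau(x)=T_*$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
For such an $x$ we have $B(e_d,\delta/8)\subset X_t(x)+\delta\cK$ at all times. So \eqref{cone2} gives $\int_0^{T_*}\!\int_{B(e_d,\delta/8)}|\nabla b|\lesssim\theta^4$. By rotation, the same holds at every point of $\partial B_1$. Using (H1) and the Poincar\'e inequality,
\[
\int_0^{T_*}\!\!\int_{B_{1+\delta/16}}(|\nabla b|+|b|)\lesssim\theta^3 .
\]
Apply Lemma~\ref{lem:barrier} and (H3) on balls of radius $\delta/16$ centered in $B_1$. This yields $\int_{B_1}f_{T_*}\lesssim\theta^4/K$ and $\int_0^{T_*}\!\int_{B_1}|\nabla b|\lesssim\theta^4$. The second bound forces $T_*=T$, and the first is then the conclusion.
\end{proof}

For the rest of the section, suppose that Proposition~\ref{prop:alive} is false. Then the set $G_0\subset B^*$ where equality holds in \eqref{stopa} at $\tau=\tau(x)$ satisfies $|B^*\setminus G_0|=o(1)$. For compact $G\subset G_0$, define
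\[
S_t(G)=\{X_t(x):x\in G,\ \tau(x)\ge t\},\qquad\beta(G,r)=\iint_{\{\dist(z,S_t(G))<r\}}|\nabla b| .
\]
Integrating the equality over $x\in G$ gives
\begin{equation}\label{lower}
\beta(G,r)\gtrsim\theta|G|\qquad\text{for }r\ge1000s_0 .
\end{equation}
We contradict this by iterating the following estimate. Let $n_0=600d^2+1$.

\begin{lemma}\label{lem:decay}
Fix $\eta>0$, and let $\omega\ge\omega_0(d,\eta)$. Let $G\subset G_0$ be compact, with
\[
|B^*\setminus G|\le\eta,\qquad\beta(G,r')\le K',\qquad1\le K'\le K,\qquad\delta e^{-L/2}\le r'\le\delta .
\]
Then there are a compact set $G'\subset G$ with $|B^*\setminus G'|\le3\eta$, and $r''\in[r'e^{-L/(2n_0)},r']$, such that
\[
\beta(G',r'')\lesssim_{d,\eta}
\begin{cases}
K(K'\Pi)^\gamma+\theta^4&\text{if }K'\le K/M_*,\\
K'/\omega&\text{if }K'>K/M_* .
\end{cases}
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:alive}]
If $K'\le K/M_*$, then
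\[
K(K'\Pi)^\gamma\le K'\,\omega A\,(\omega A/M_*)^{1/(d-1)}\le K'/\omega .
\]
So in both cases Lemma~\ref{lem:decay} replaces $K'$ by $\max\{1,K'\omega^{-1/2}\}$. Start from $K'=K=\omega^{300d^2}$, $r'=\delta$ and $\eta=3^{-n_0}|B^*|/2$. After $n_0-1$ steps we reach $K'=1$. One more step gives $G$ and $r$ with
\[
|G|\ge|B^*|/2,\qquad r\ge\delta e^{-L/2},\qquad\beta(G,r)\lesssim K\Pi^\gamma+\theta^4\lesssim\theta^4 .
\]
This contradicts \eqref{lower}.
\end{proof}

It remains to prove Lemma~\ref{lem:decay}. Fix $G,r',K'$ as in its statement, and write $S_t=S_t(G)$. Implicit constants may now depend on $\eta$, and alive points are understood to belong to $G$.

\subsection{Choice of a scale and of good cubes}

\paragraph{A block of scales.}
Let $r_j=r'K^{-(5d+20)j}$, and let $J$ be maximal with $r_{J+1}\ge r'e^{-L/(2n_0)}$. Then $J\gtrsim L/\log K$. Put $b^{(J+1)}=b$ and $b^{(j)}=b^{(j+1)}*\m_{r_j}$.

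Let $\Xi(t)$ attain the minimum defining $\Exc_*(b_t,B_{10})$, and set $\iota_j=|\nabla b^{(j)}|_*-\Xi:\nabla b^{(j)}\ge0$. Then
\[
\Exc_*(b^{(j+1)},B(z,r_j))/|B_{r_j}|=(\iota_{j+1}*\m_{r_j}-\iota_j)(z).
\]
Integrate this in time and over the ball of radius $3+r_1+\dots+r_{j-1}$. The sum over $1\le j\le J$ is bounded by a telescoping sum, which is at most $W$. Also, the sets $\{r_{j+1}\le\dist(z,S_t)<r_j\}$ are disjoint and carry total cost at most $K'$.

Since $\log K=o(\omega)$, there is $j$ such that $r:=r_j$, $\epsilon:=10r_{j+1}$ and $\bar b:=b^{(j+1)}$ satisfy
\begin{equation}\label{block}
\int\!\!\int_{B_3}r^{-d}\Exc_*(\bar b_t,B(z,r))\di z\di t\le\Pi,\qquad\iint_{\{\epsilon/10\le\dist(z,S_t)<r\}}|\nabla b|\le\varphi K' .
\end{equation}
Here $\bar b=b*\varrho$ for an even probability kernel $\varrho$ supported in $B_{\epsilon/5}$. The ratio $\epsilon/s_0$ exceeds any fixed power of $K$.

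\paragraph{Active cubes.}
By a \emph{cube} we mean a closed dyadic cube $Q$ that meets $G$ and has side $E_Q\in[s_0,r]$. Choose $x_Q\in G\cap Q$ maximizing $\tau$. Set $\tau_Q=\tau(x_Q)$, $z_Q(t)=X_t(x_Q)$, and
\[
t_Q=\max\{\tau(x):x\in G,\ x_Q-x\in\Gamma_1\text{ has depth in }[100dE_Q,r]\},\qquad J_Q=(t_Q,\tau_Q],
\]
with $\max\emptyset=0$. We call $Q$ \emph{alive} at times $t\le\tau_Q$ and \emph{active} at times $t\in J_Q$.

Let $R$ be a cube and let $E'\in[\epsilon,E_R]$ be dyadic. Consider two cubes of side $E'$ in the same vertical column of $R$, at distance at least $100dE'$. They are never active together, since $t_Q$ for the lower one is at least $\tau_Q$ for the upper one. So at each time
\begin{equation}\label{sparse}
\#\{Q\subset R\text{ active},\ E_Q=E'\}\lesssim(E_R/E')^{d-1}.
\end{equation}
It follows that
\begin{equation}\label{motion}
\sum_{Q\subset R,\ E_Q=E'}(E')^{d-1}\int_{J_Q}|\dot z_Q-\dot z_R|\di t\lesssim\theta^{1/2}(\log K)\,E_R^d=o(E_R^d).
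\end{equation}
To see this, telescope $\dot z_Q-\dot z_R$ along the ancestors of $Q$. By \eqref{sparse} and \eqref{rigid}, the difference between an intermediate cube of side $s$ and its parent contributes $\lesssim s^{d-1}\theta^{1/2}s$ to the sum. There are $\lesssim\log K$ values of $s$.

\paragraph{The interior and the front.}
Define
\begin{align*}
\cU_t&=S_t+\{z\in\Gamma_{10}:\epsilon\le-z_d\le2r\},\\
\cU_t^+&=S_t+\{z\in\Gamma_{20}:\epsilon/2\le-z_d\le3r\},\\
\cF_t&=\{\dist(z,S_t)<\epsilon\}\setminus\cU_t .
\end{align*}
We call $\cF_t$ the \emph{front}. Suppose that $x$ is alive and that $z-X_t(x)\in\Gamma_{20}$ has depth in $[s,2s)$, where $s\in[\epsilon/4,3r]$ is dyadic. Then
\begin{equation}\label{cover}
z\in z_R(t)+s\cK,\qquad\text{for a cube $R\ni x$ with }\frac s{200d}<E_R\le\frac s{100d}.
\end{equation}
Summing \eqref{cone2} over these $R$ and $s$ gives
\begin{equation}\label{inside}
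\int\!\!\int_{\cU^+_t}|\nabla b|\lesssim\theta^4\log K .
\end{equation}
Since $\cU_t+B_{\epsilon/5}\subset\cU_t^+$, \eqref{block} and \eqref{inside} imply
\begin{equation}\label{slow}
\iint_{\{\dist(z,S_t)<r/2\}\setminus\cF_t}|\nabla\bar b|\lesssim\varphi K'+1 .
\end{equation}

\paragraph{Good cubes.}
Fix a dyadic $E\in[rK^{-5d}/2,rK^{-5d}]$, so that $\epsilon\le K^{-19}E$. Put $H=100dE$ and $B_Q(t)=B(z_Q(t),20dH)$. At each time, the balls $B_Q(t)$ of the alive cubes of side $E$ have bounded overlap.

\begin{lemma}\label{lem:good}
After discarding cubes of total volume at most $3\eta/2$, every remaining cube $Q$ of side $E$ has the following properties. We call these cubes \emph{good}.
\begin{itemize}
\item[(i)] We have $\int_0^{t_Q\wedge\tau_Q}\!\int_{B(z_Q(t),H/4)}|\nabla b|\lesssim\theta^4E^d$. Moreover $\int_{B(z_Q(t),H/4)}f_t\lesssim\theta^4E^d/K$ for $t\le t_Q\wedge\tau_Q$.
\item[(ii)] There are a unit vector $e$, independent of time, vectors $a_Q(t)\perp e$ with $|a_Q|\le1$, and a bounded function $g\ge0$, such that $\bar b_t$ satisfies \eqref{dir} on $B_Q(t)$ for all $t\in J_Q$.
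\item[(iii)] Writing $\langle\psi\rangle=E^{-d}\int_{J_Q}\int_{B_Q(t)}\psi$, we have
\begin{gather*}
\langle|\nabla b|+|\nabla\bar b|\rangle\lesssim K',\qquad\langle g\rangle\lesssim\Pi,\qquad\langle|\nabla\bar b|\mathbf 1_{\R^d\setminus\cF_t}\rangle\lesssim\varphi K'+1,\\
\langle\iota+w\rangle\lesssim W,\qquad\langle w_1\rangle\lesssim1,\qquad\langle|b-\bar b|+|b^0-\bar b|\rangle\lesssim K^{-18}E .
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Call $x'\in G$ \emph{premature} if there is $x\in G$ with $\tau(x)>\tau(x')$ such that $x'-x\in\Gamma_2$ has depth in $[\epsilon,r]$. In that case $B(X_t(x'),1000s_0)\subset\cU_t^+$ for $t\le\tau(x')$. Integrate the equality in \eqref{stopa} over such $x'$ and use \eqref{inside}. The premature points have measure $\lesssim\theta^3\log K=o(1)$.

Discard $Q$ unless $Q+3He_d$ contains a point $x^+\in G$ that is not premature. This removes volume at most $\eta+o(1)$. The point $x^+$ competes in the definition of $t_Q$. If $x$ is a competitor and $x_Q-x$ has depth at least $10H$, then $x^+-x\in\Gamma_2$, so $\tau(x^+)\ge\tau(x)$. Thus $t_Q=\tau(x)$ for some competitor with depth in $[H,10H]$. For $t\le t_Q\wedge\tau_Q$, the ball $B(z_Q(t),H/4)$ then lies in $X_t(x)+s\cK$ for a fixed dyadic $s\simeq H$. Now \eqref{cone2} gives (i).

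(ii) Fix a dyadic $\ell\in[r/(200d),r/(100d)]$, and a cube $R$ of side $\ell$. Order the cubes $Q\subset R$ of side $E$ by increasing $\tau_Q$. Split them into consecutive groups of $\lceil K(\ell/E)^{d-1}\rceil$ cubes, the last group possibly being smaller. Let $t^i$ be the largest $\tau_Q$ in the $i$-th group, and let $t^0=0$.

Discard the cubes of the $i$-th group that are active at time $t^{i-1}$. By \eqref{sparse} this removes volume $\lesssim\ell^d/K$ in total. The remaining cubes of the $i$-th group satisfy $J_Q\subset(t^{i-1},t^i]$. Discard also the cubes with $\int_{J_Q}|\dot z_Q-\dot z_R|>E$. By \eqref{motion} this removes volume $o(\ell^d)$.

For each remaining $Q$, the balls $B_Q(t)-z_R(t)$, $t\in J_Q$, lie in one fixed ball of radius $21dH$ contained in $B_{r/8}$. Apply Lemma~\ref{lem:dir}, dilated by $r/4$, to the fixed balls of the $i$-th group. Here $m\lesssim KE/r$, so $m^{1/(2d)}\lesssim K^{-2}$. This defines $e$ for each $Q$. For $t\in(t^{i-1},t^i]$, the field $v=\bar b_t(z_R(t)+\cdot)$ then determines $g$ and $a_Q(t)$.

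(iii) At each time only one group of $R$ is involved. By bounded overlap and \eqref{dir0},
\[
\sum_{Q\subset R}E^d\langle g\rangle\lesssim\int_0^{\tau_R}\Big(\Exc_*(\bar b_t,B(z_R(t),r/2))+K^{-2}\int_{B(z_R(t),r/2)}|\nabla\bar b_t|\Big)\di t .
\]
The excess here is at most $\Exc_*(\bar b_t,B(z,r))$ for every $z\in B(z_R(t),r/2)$. Summing over $R$ and using \eqref{block}, we get $\sum_QE^d\langle g\rangle\lesssim\Pi+1/K\lesssim\Pi$.

The other bounds in (iii) hold in the same averaged form. They follow from $\beta(G,r')\le K'$, \eqref{slow}, (H2), \eqref{steep}, and $\int\!\int_{B_3}(|b-\bar b|+|b-b^0|)\lesssim\epsilon K$. By Chebyshev's inequality, all of them hold for each cube after discarding a further volume $\eta/4$.
\end{proof}

\subsection{Decay when the cost is small}

\begin{proof}[Proof of Lemma~\ref{lem:decay} when $K'\le K/M_*$]
Let $\Lambda=C_1K'$, where $C_1=C_1(d,\eta)$ is large. Then $\Lambda\Pi=o(1)$ and $\Lambda=o(K)$. Fix a good cube $Q$, and put $\mathsf A=P_e+\Lambda\,e\otimes e$. By \eqref{dir},
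\begin{equation}\label{aniso}
|\mathsf A\nabla\bar b\,\mathsf A^{-1}|\lesssim\frac{|\nabla\bar b|}\Lambda+\Lambda g\le2a_Q\cdot(\mathsf A\nabla\bar b\,\mathsf A^{-1})e+2\Lambda g .
\end{equation}
For $x\in G\cap Q$ with $\tau(x)>t_Q$, and for $t\in I_x=[t_Q,\tau(x)]$, define
\[
\Theta^x_t(z)=X_t(x)+E\mathsf A^{-1}z,\qquad v^x_t=E^{-1}\mathsf A\big(\bar b_t\circ\Theta^x_t-\dot X_t(x)\big)\quad\text{on }B_1 .
\]
The thin ellipsoid $\Theta_t^x(B_1)$ lies in $B(z_Q(t),H/4)$. By \eqref{aniso}, $v^x$ satisfies the first hypothesis of Lemma~\ref{lem:barrier}, with $n=e$, $C_0=C_0(d)$ and error $C\Lambda g\circ\Theta^x$.

We claim the following bounds, with double integrals taken over $I_x\times B_1$:
\begin{gather*}
\iint|v^x|\lesssim\frac{K'}\Lambda+\Lambda\Pi+K^{-17},\qquad\iint g\circ\Theta^x\lesssim\Pi,\qquad\iint w\circ\Theta^x\lesssim W,\\
\iint\frac\Lambda E\,|b-\bar b|\circ\Theta^x\lesssim K^{-17},\qquad\int_{B_1}f_{t_Q}\circ\Theta^x_{t_Q}\lesssim\frac{\theta^4}K .
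\end{gather*}
Since $X_t$ preserves measure, Lemma~\ref{lem:good} gives these bounds after integration in $E^{-d}\di x$. For the first one, use \eqref{aniso} and
\[
|v^x(z)|\le\int_0^1|\mathsf A\nabla\bar b\,\mathsf A^{-1}|(\Theta^x(sz))\di s+\frac\Lambda E\,|\bar b-b^0|(X_t(x)).
\]
So, after discarding points of total measure at most $\eta/2$, the bounds hold for each remaining $x$, with constants independent of $C_1$. We may take the remaining set $G'$ compact and disjoint from the faces of the cubes.

Choose $C_1$ so large that $\iint|v^x|$ is below a small dimensional constant. Lemma~\ref{lem:barrier} and (H3) then give
\begin{equation}\label{ellipsoid}
\int_{I_x}\fint_{\Theta^x_t(B_{1/4})}|\nabla b|\lesssim K(K'\Pi)^\gamma+\theta^4 .
\end{equation}

It remains to cover a neighborhood of $S_t(G')$ by few ellipsoids. For $x,x'\in G'\cap Q$, let $\rho(t)=E^{-1}|\mathsf A(X_t(x)-X_t(x'))|$. While $\rho\le1$, the two ellipsoids share a fixed fraction of their volume, so $|\dot\rho|\lesssim_d\int_{B_1}(|v^x|+|v^{x'}|)$. Therefore $\rho(t_Q)\le1/16$ implies $\rho\le1/8$ on $I_x\cap I_{x'}$.

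Split $\{x\in G'\cap Q:\tau(x)>t_Q\}$ into $\lesssim\Lambda$ relatively closed classes in which $\rho(t_Q)\le1/16$. In each class choose a point maximizing $\tau$. For $t\in J_Q$, the ellipsoids $\Theta^x_t(B_{1/4})$ of the chosen points that are alive cover the $E/K$-neighborhood of $S_t(G'\cap Q)$. Each has volume $\simeq E^d/\Lambda$. Sum \eqref{ellipsoid} over the chosen points and the good cubes, and use Lemma~\ref{lem:good}(i) for times $t\le t_Q$. This proves the assertion with $r''=E/K$.
\end{proof}

\subsection{Decay when the cost is large}

\begin{proof}[Proof of Lemma~\ref{lem:decay} when $K'>K/M_*$]
By \eqref{par}, we now have $\varphi K'\ge1$ and $K'\ge\omega$. Let $G'$ be the part of $G$ covered by good cubes, and let $r''=H/8$. By Lemma~\ref{lem:good}(i), it suffices to show for each good cube $Q$ that
\begin{equation}\label{target}
\int_{J_Q}\int_{B(z_Q(t),H/4)}|\nabla b|\lesssim\frac{K'}\omega E^d .
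\end{equation}
We use the variable $(z-z_Q(t))/H$ and keep the same names for all objects. Thus $b$ and $\bar b$ now stand for $(b-\dot z_Q)/H$ and $(\bar b-\dot z_Q)/H$, and $\epsilon\le K^{-19}$.

\step{Step 1: the direction $e$.}
Suppose that $e$ makes an angle larger than $1/100$ with both $e_d$ and $-e_d$. At a time that is not steep there is then a unit vector $\vartheta\perp e$ with $n\cdot\vartheta\ge1/200$. Convolving \eqref{mono} with $\varrho$ and using \eqref{dir},
\[
|\nabla b|*\varrho\lesssim|\partial_\vartheta\bar b|+\iota*\varrho\le\big(g\cdot(|\nabla b|*\varrho)\big)^{1/2}+\iota*\varrho .
\]
So $|\nabla b|*\varrho\lesssim g+\iota*\varrho$ on $B_1$. Steep times are controlled by $w_1$, and \eqref{target} follows from Lemma~\ref{lem:good}(iii).

We may therefore assume that $e$ is within angle $1/100$ of $e_d$. Use coordinates $z=(\xi,y)\in e^\perp\times\R$. From now on, horizontal and vertical refer to these coordinates.

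\step{Step 2: two sliding blocks.}
Let $\cC=(-1,1)^{d-1}\times(-10d,10d)$, and let $\cC^+$ and $\cC^-$ be its top and bottom layers of height $1$. Fix $t\in J_Q$. The bottom layer lies in $\cU_t$, since $x_Q$ is alive. The top layer does not meet $\cF_t$, since an alive point near it would compete in the definition of $t_Q$.

Let $h_t(\xi)=\sup\{y:(\xi,y)\in\cF_t\cap\cC\}$, with $\sup\emptyset=-\infty$. Every point of $\cC$ lying at least $4\epsilon$ below a point of $\cF_t\cap\cC$ belongs to $\cU_t$. Hence $\cF_t\cap\cC\subset\{h_t-4\epsilon\le y\le h_t\}$. Moreover, $\cC\cap\{y<h_t-4\epsilon\}$ is covered by the sets in \eqref{cover} with $s\lesssim1$ and $|z_R|\lesssim1$. By \eqref{cone2},
\begin{equation}\label{q}
q_t(\xi):=\int_{-10d<y<h_t(\xi)-4\epsilon}f_t\di y\qquad\text{satisfies}\qquad\int q_t\di\xi\lesssim\bar q:=\frac{\theta^4\log K}K .
\end{equation}

Let $V^\pm(t)=\fint_{\cC^\pm}\bar b_t$, and let $\Delta(t)=|V^+-V^-|$ be the sliding speed. Put
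\[
\sigma=\int_\cC|\nabla\bar b|,\qquad U=\int_{\cC\setminus\cF_t}|\nabla\bar b|,\qquad\cT=\Big(\sigma\int_\cC g\Big)^{1/2},\qquad\cT_0=\Big(U\int_\cC g\Big)^{1/2}.
\]
By \eqref{dir} and the Poincar\'e inequality,
\[
\int_\cC|\nabla_\xi\bar b|\le\cT,\qquad\Delta\lesssim_d\sigma,\qquad|e\cdot(V^+-V^-)|\lesssim_d\cT .
\]
Define
\[
j_t(\xi)=\int_{(\xi,y)\in\cC\setminus\cF_t}|\partial_y\bar b|\di y+\sum_\pm\int_{(\xi,y)\in\cC^\pm}|\bar b-V^\pm|\di y ,
\]
and define $j'_t$ in the same way using only vertical components. Then $\int j_t\lesssim U$ and, by \eqref{dir}, $\int j'_t\lesssim\cT_0$. Integration along vertical lines gives
\begin{equation}\label{blocks}
|\bar b-V^+|\le j_t(\xi)\quad\text{for }y>h_t(\xi),\qquad|\bar b-V^-|\le j_t(\xi)\quad\text{for }y<h_t(\xi)-4\epsilon .
\end{equation}
The vertical components satisfy the same bounds with $j_t'$. Therefore, on $\cC$,
\begin{equation}\label{decomp}
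b-V^+=(V^--V^+)\mathbf 1_{\{y<h_t-4\epsilon\}}+Z+Z',\qquad|Z|\le j_t,\quad|e\cdot Z|\le j'_t,
\end{equation}
where $Z'=b-\bar b+(\bar b-V^+)\mathbf 1_{\{h_t-4\epsilon\le y\le h_t\}}$ satisfies $\norm{Z'}_{L^1(\cC)}\lesssim\norm{b-\bar b}_{L^1(\cC)}+\epsilon\sigma$.

Integrate \eqref{mono}, with $\vartheta=n$, against a cutoff and then by parts. Using \eqref{decomp},
\[
\int_{B_{1/4}}|\nabla b|\lesssim\int_\cC(|b-V^-|+\iota)\lesssim\Delta+U+\norm{Z'}_{L^1}+\int_\cC\iota .
\]
By Lemma~\ref{lem:good}(iii), it now suffices to prove
\begin{equation}\label{slip}
\int_{J_Q}\Delta\di t\lesssim K'/\omega .
\end{equation}

\step{Step 3: short time intervals.}
Set
\[
\mu=(\Pi/K')^{1/2},\qquad N_0=K'+\frac1\mu,\qquad D=\omega^2\mu,\qquad\nu=\frac{K'}{\omega KN_0},\qquad\lambda=\frac\nu D .
\]
Here $\mu$ is the typical slope of the front, $D$ is the thickness of a slab containing most of it, and $\lambda$ and $\nu$ are the horizontal and vertical resolutions at which we will examine it.

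Let $M=K/K'\le M_*$. Then $K\mu=(\omega AM)^{1/2}$ and $1/\lambda=\omega^3(M+(\omega AM)^{1/2})\le2\omega^3M_*$. From \eqref{par} we get $K^{-1}\le D=o(1)$, $\lambda=o(1)$, $\nu\ge K^{-2}$, and
\begin{equation}\label{small}
\frac{\omega KD\varphi}\lambda\le2\omega^{-1/2},\qquad\frac{\omega K\bar q}\lambda\le2\omega^{-2}\log K,\qquad\omega K\mu\varphi^{1/2}\le\omega^{-2}.
\end{equation}
Since $KD\ge1$ and $\omega\mu\lambda=\nu/\omega$, it follows that
\begin{equation}\label{small2}
\omega\varphi D+\bar q+\omega\mu\lambda+\epsilon=o(\nu).
\end{equation}

By Lemma~\ref{lem:good}(iii), and by \eqref{cone1} for the term $V^-$, the function
\[
\frac\sigma{K'}+\frac U{\varphi K'}+\frac\cT{\mu K'}+\frac{\cT_0}{\varphi^{1/2}\mu K'}+|V^-|+K^{18}\norm{Z'}_{L^1}
\]
has integral $\lesssim1$ over $J_Q$. Divide $J_Q$ into $\lesssim N_0$ intervals $I$ on each of which its integral is at most $c/N_0$, with $c=c(d)$ small. Then
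\begin{equation}\label{shift}
\int_I|V^+|\di t\le\frac14,\qquad\int_I|e\cdot V^+|\di t\le\mu=o(D).
\end{equation}

\step{Step 4: the front is flat when the blocks slide fast.}
Call $t$ \emph{fast} if $\Delta>0$, $U\le\omega\varphi\Delta$ and $\cT\le\omega\mu\Delta$. The other times contribute at most $\int(U/(\omega\varphi)+\cT/(\omega\mu))\lesssim K'/\omega$ to \eqref{slip}.

At a fast time, call $\xi$ \emph{regular} if $j_t(\xi)\le\Delta/4$. The other $\xi$ have measure $\lesssim\omega\varphi$. For regular $\xi$ the height $h_t(\xi)$ is finite, since otherwise $\Delta\le2j_t(\xi)$. By \eqref{blocks}, for regular $\xi$ and $\xi'$,
\begin{gather}
\int_{h_t(\xi)-4\epsilon}^{h_t(\xi)}|\partial_y\bar b(\xi,y)|\di y\ge\frac\Delta2,\label{jump}\\
\frac\Delta2\big(|h_t(\xi)-h_t(\xi')|-4\epsilon\big)\le\int_{-10d}^{10d}|\bar b(\xi,y)-\bar b(\xi',y)|\di y .\notag
\end{gather}
Let $\cP\subset(-1,1)^{d-1}$ be a horizontal cube of side $l$, at least half of which is regular. Let $h_\cP$ be a median of $h_t$ over its regular part. The last inequality and the Poincar\'e inequality in $\xi$ give
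\begin{equation}\label{flat}
\fint_\cP\mathbf 1_{\rm regular}\,|h_t-h_\cP|\di\xi\lesssim\epsilon+\frac l\Delta\fint_\cP\int_{-10d}^{10d}|\nabla_\xi\bar b|\di y\di\xi .
\end{equation}
For $\cP=(-1,1)^{d-1}$ the right side is $\lesssim\omega\mu=D/\omega$. So there is a height $Y(t)$ such that $|h_t-Y(t)|\le D$ outside a set of measure $o(1)$.

For an interval $I$ and $y_0\in D\mathbb Z$, let $I(y_0)$ be the set of fast times $t\in I$ with $Y(t)\in[y_0,y_0+D)$. Call the pair $(I,y_0)$ \emph{visited} if this set is nonempty.

\step{Step 5: there are $\lesssim N_0$ visited pairs.}
Consider the cubes $Q'$ of a fixed side $\simeq D$, in the present units, that lie at distance $\lesssim1$ from $Q$. There are $\lesssim D^{-d}$ of them. They are contained in boundedly many cubes of the same size as $Q$. By \eqref{sparse}, $\lesssim D^{1-d}$ of them are active at any time. By \eqref{motion} and \eqref{rigid},
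\[
\sum_{Q'}\int_{J_{Q'}\cap J_Q}|\dot z_{Q'}|\di t\lesssim D^{1-d}.
\]

Let $t\in I(y_0)$. Each point of $\cF_t\cap\cC$ is within $\epsilon$ of $X_t(x)$ for some alive $x$. A cube $Q'$ containing this $x$ is active. Otherwise $t\le t_{Q'}$, and the point would lie in $\cU_t$. By Step 4, at time $t$ there are thus $\gtrsim D^{1-d}$ active cubes $Q'$ with $|e\cdot z_{Q'}(t)-y_0|\lesssim D$.

For fixed $Q'$ and $I$, this can happen for $\lesssim1+D^{-1}\int_{I\cap J_{Q'}}|\dot z_{Q'}|$ values of $y_0$. The number of pairs $(Q',I)$ with $I\cap J_{Q'}\ne\emptyset$ is $\lesssim D^{-d}+N_0D^{1-d}$. Indeed, $Q'$ is active at the left endpoint of every such $I$ except the first. Double counting shows that there are $\lesssim N_0+1/D\lesssim N_0$ visited pairs.

\step{Step 6: sliding within one slab.}
Fix a visited pair, and let $t_0$ be the left endpoint of $I$. We claim that
\begin{equation}\label{slab}
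\int_{I(y_0)}\Delta\di t\lesssim K\nu+\int_I\int_{\cC\cap\{|y-y_0|\le6D\}}w .
\end{equation}
Summing over the visited pairs then gives $\lesssim N_0K\nu+W\lesssim K'/\omega$, which proves \eqref{slip}.

To prove \eqref{slab}, use the coordinate $z-\int_{t_0}^tV^+$, which moves with the upper block. By \eqref{shift}, this shifts $\xi$ by at most $1/4$ and $y$ by $o(D)$. For $p\in[-\frac12,\frac12]^{d-1}$ let $\cP_k=p+[-k\lambda,k\lambda]^{d-1}$. Let $y_*=y_*(p)$ be the largest number in $[y_0-4D,y_0+3D]$ such that
\[
\int_{\cP_2\times[y_0-4D,y_*]}f_{t_0}\le\nu\lambda^{d-1}.
\]
We use two functions with values in $[0,1]$, independent of time in the moving coordinates:
\begin{align*}
\zeta&=1\text{ on }\cP_1\times[y_0-3D,y_*+3\nu],&\zeta&=0\text{ outside }\cP_2\times[y_0-4D,y_*+4\nu],\\
\zeta'&=1\text{ on }\cP_2\times[y_0-4D,y_*],&\zeta'&=0\text{ outside }\cP_3\times[y_0-5D,y_*+\nu].
\end{align*}
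Each is the product of a horizontal cutoff and two monotone vertical cutoffs. Their horizontal gradients are $\lesssim1/\lambda$, their vertical derivatives are $\lesssim1/\nu$, and their variation along each vertical line is at most $2$.

Since $\cL\zeta=(b-V^+)\cdot\nabla\zeta$, and likewise for $\zeta'$, \eqref{decomp} gives
\[
\int f\,(|\cL\zeta|+|\cL\zeta'|)\di y\lesssim\mathcal E_t(\xi):=\frac{Dj_t+\sigma q_t}\lambda+j'_t+\frac{\cT q_t}\nu+\frac1\nu\int|Z'|\di y .
\]
Recall that $K'/N_0=\omega K\nu$ and $\mu/\nu\le1/\lambda$. By the choice of $I$, \eqref{q} and \eqref{small},
\[
\int_I\!\int\mathcal E\lesssim\omega K\nu\Big(\frac{D\varphi+\bar q}\lambda+\varphi^{1/2}\mu\Big)+\frac{K^{-18}}\nu=o(\nu).
\]
Hence $\int_I\int_{\cP_3}\mathcal E=o(\nu\lambda^{d-1})$ for all $p$ outside a set of measure $o(1)$. Call these $p$ \emph{admissible}. The definition of $y_*$ gives $\int f_{t_0}\zeta\lesssim\nu\lambda^{d-1}$. It also gives $\int f_{t_0}\zeta'\ge\nu\lambda^{d-1}$ when $y_*<y_0+3D$. For admissible $p$, the two parts of (H3) therefore yield
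\begin{gather}
\int_I\!\int|\nabla b|\,\zeta\lesssim K\nu\lambda^{d-1}+\int_I\!\int w\zeta,\label{burn}\\
\int f_t\zeta'\ge\tfrac12\nu\lambda^{d-1}\quad\text{for all }t\in I,\qquad\text{if }y_*<y_0+3D.\label{persist}
\end{gather}

Now fix $t\in I(y_0)$. By Step 4, \eqref{q} and Chebyshev's inequality, there is a set of admissible $p$, of measure at least $1/2$, for which:
\begin{itemize}
\item the non-regular points form a fraction $\lesssim\omega\varphi$ of $\cP_3$;
\item $|h_t-Y(t)|\le D$ on at least nine tenths of $\cP_3$;
\item $\fint_{\cP_3}q_t\lesssim\bar q$ and $\fint_{\cP_3}\int|\nabla_\xi\bar b|\di y\di\xi\lesssim\omega\mu\Delta$.
\end{itemize}
For such a $p$ let $\bar h=h_{\cP_3}$. In the moving coordinates, $\bar h\in[y_0-2D,y_0+3D]$. By \eqref{flat} and \eqref{small2},
\begin{equation}\label{flat2}
\fint_{\cP_3}\mathbf 1_{\rm regular}\,|h_t-\bar h|\di\xi=o(\nu).
\end{equation}

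We claim that $\bar h\le y_*+2\nu$. If not, then $y_*<y_0+3D$, and $\zeta'$ is supported below the height $\bar h-\nu$. Split its support into the part below $h_t-4\epsilon$ and the rest. Over a regular $\xi$ the rest has length at most $|h_t-\bar h|$, and over any other $\xi$ it has length $\lesssim D$. So by \eqref{flat2} and \eqref{small2},
\[
\int f_t\zeta'\lesssim\lambda^{d-1}\big(\bar q+o(\nu)+\omega\varphi D\big)=o(\nu\lambda^{d-1}).
\]
This contradicts \eqref{persist} and proves the claim.

By \eqref{flat2}, at least half of the points of $\cP_{1/2}$ are regular and satisfy $|h_t-\bar h|\le\nu/2$. For these points, the claim shows that the $\epsilon$-neighborhood of the segment in \eqref{jump} lies in $\{\zeta=1\}$. Since $|\nabla\bar b|\le|\nabla b|*\varrho$, we conclude that
\[
\Delta(t)\lambda^{d-1}\lesssim\int|\nabla b_t|\,\zeta .
\]
Integrate this over the selected $p$ and over $t\in I(y_0)$. Then apply \eqref{burn} to each admissible $p$. A given point belongs to the support of $\zeta$ only for a set of $p$ of measure $\lesssim\lambda^{d-1}$, so we obtain \eqref{slab}.
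\end{proof}

This completes the proof of Proposition~\ref{prop:key}, and hence of \eqref{main}.

\section{Mixing estimates}\label{sec:mix}

We finish the proof of Theorem~\ref{thm:intro} and add the corresponding bound for the functional mixing scale.

\begin{proposition}
Let $b$ be as in Theorem~\ref{thm:intro}. Then \eqref{mix} holds. Furthermore, if $\bar u\in BV\cap L^\infty(\T^d)$ is nonzero and has mean zero, then
\[
\norm{u_t}_{\dot H^{-1}}\ge\exp\Big(-C\big(1+\Cost_t(b)\big)^{2-\frac1{3d^2}}\Big),
\]
where $C$ depends only on $d$, $\norm{\bar u}_{BV}$, $\norm{\bar u}_{L^\infty}$ and $\norm{\bar u}_{L^2}$.
\end{proposition}

\begin{proof}
Let $\varepsilon<1/3$, and let $\varrho_\varepsilon$ be a probability kernel supported in $B_\varepsilon$. For $\bar u\in BV\cap L^\infty$, \eqref{main} gives
\begin{equation}\label{moll}
\norm{u_t-u_t*\varrho_\varepsilon}_{L^1}\lesssim\frac{\norm{\bar u}_{BV}+\norm{\bar u}_{L^\infty}(1+\Cost_t(b))}{\log(1/\varepsilon)^\alpha}.
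\end{equation}
Take $\bar u=\mathbf 1_\Omega$ and $\varrho_\varepsilon=\m_\varepsilon$. If the set is mixed at scale $\varepsilon$, the left side is at least $\kappa$. Since $1/\alpha=2-1/(3d^2)$, this proves \eqref{mix}.

For the second statement let $\varrho_\varepsilon$ be a standard mollifier. Conservation of the $L^2$ norm gives
\[
\norm{\bar u}_{L^2}^2\le\norm{\bar u}_{L^\infty}\norm{u_t-u_t*\varrho_\varepsilon}_{L^1}+\frac C\varepsilon\norm{u_t}_{\dot H^{-1}}\norm{\bar u}_{L^2}.
\]
Choose $\log(1/\varepsilon)=C'(1+\Cost_t(b))^{1/\alpha}$ with $C'$ large. By \eqref{moll}, the first term on the right is at most half of the left side, and the claim follows.
\end{proof}

Theorem~\ref{thm:intro} does not determine the true cost of mixing. Our gain over $1/2$ also decreases with the dimension, through the exponent $\gamma$ in Lemma~\ref{lem:barrier}.

\begin{openquestion}
What is the supremum of the exponents $\alpha$ for which \eqref{main} holds? Does it tend to $1/2$ as $d\to\infty$?
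\end{openquestion}

\end{document}
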